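\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\viol}{\mathrm{viol}}
\newcommand{\infl}{\mathrm{Inf}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The standard simplex at negative correlation\\ and optimal coloring of nearly bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Color $\R^n$ with $k$ colors, and let $X,Y$ be standard Gaussian vectors with correlation $-1+\e$. The negative half of the Standard Simplex Conjecture asserts that the regular simplex partition minimizes the probability that $X$ and $Y$ get the same color. We prove it for every $k$ and every $\e\le 1/k$ up to a universal constant factor in $\e$, and for all $\e\in(0,1]$ up to a factor $O(\sqrt{\log k})$ in $\e$. When $k\to\infty$ and $k\e\to0$ the factor tends to $1$, and the infimum over all colorings and dimensions is
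$$\left((1+o(1))\frac{k\e}{\pi e}\right)^{(k-1)/2}.$$
For colorings by an arbitrary graph $H$ we show that the exponent of $\e$ is determined by the $\Z_2$-coindex of $\mathrm{Hom}(K_2,H)$. We deduce matching algorithms and NP-hardness results for $H$-coloring graphs that almost map to a long odd cycle.
\end{abstract}

\section{Introduction}

The subject of this paper is an extremal problem for partitions of Gaussian space, and the approximation thresholds that it governs. Let $A_1,\ldots,A_k$ be a partition of $\R^n$, let $\gamma_n$ be the standard Gaussian measure, and let $X,Y$ be standard Gaussian vectors with correlation $\rho$, i.e. $\E[XY^T]=\rho I_n$. Then
\begin{equation}\label{eq:stab}
\sum_{i=1}^k\Pr[X,Y\in A_i]=\sum_{i=1}^k\gamma_n(A_i)^2+\rho\sum_{i=1}^k\left\|\int_{A_i}x\,d\gamma_n(x)\right\|_2^2+O(\rho^2).
\end{equation}
Khot and Naor~\cite{KN} tied the hardness of kernel clustering to the largest possible coefficient of $\rho$ in~\eqref{eq:stab}. Their propeller conjecture on this coefficient is now a theorem~\cite{HJN,OAIprop,Hprop}, and so is the Unique Games Conjecture~\cite{OAIugc}. For partitioning problems of this type, the remaining obstacle to a sharp threshold is therefore the geometry of the full quantity~\eqref{eq:stab}.

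For coloring problems the relevant correlations are negative. From now on $\rho=-1+\e$ with $\e\in(0,1]$. Let $H$ be a loopless graph on $[k]=\{1,\ldots,k\}$ with at least one edge. Let $\overline E$ be the set of ordered pairs $(i,j)$ that are not edges of $H$, including the pairs $(i,i)$. A randomized coloring is a measurable map $f$ from $\R^n$ to the probability simplex $\Delta_k$. Define
$$
V_\e(f)=\sum_{(i,j)\in\overline E}\E[f_i(X)f_j(Y)],\qquad N_H(\e)=\inf_{n\ge 1}\ \inf_{f:\R^n\to\Delta_k}V_\e(f).
$$
We write $N_k$ when $H=K_k$. The regular simplex partition colors $x\in\R^k$ by the index of its largest coordinate. This is the rounding of Frieze and Jerrum~\cite{FJ}, and its value is
$$S_k(\e)=\Pr\Big[\operatorname*{argmax}_{i\in[k]}X_i=\operatorname*{argmax}_{i\in[k]}Y_i\Big].$$
The negative half of the Standard Simplex Conjecture of Isaksson and Mossel~\cite{IM} predicts that $N_k(\e)=S_k(\e)$.

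For $k=2$ this is Borell's theorem~\cite{Bor85}. Heilman~\cite{Hcut} proved it for $k=3$ and $\e\ge\frac12$. The analogous conjecture for positive correlations is false for large $k$, as shown by Lu~\cite{Lu}, although its limiting form as $\rho\to1$ is the multi-bubble theorem of Milman and Neeman~\cite{MN}. At the other endpoint $\rho\to-1$, estimates that treat one cell at a time are far from the truth. A half-space of measure $\frac13$ contains both $X$ and $Y$ with probability $e^{-\Omega(1/\e)}$, whereas $S_k(\e)$ has order $\e^{(k-1)/2}$.

\medskip
\noindent{\bf Geometric results.} Our main theorem compares every coloring with the simplex, for every number of colors and every negative correlation.

\begin{theorem}\label{thm:main}
There is a universal constant $c>0$ such that for all $k\ge2$ and $\e\in(0,1]$,
\begin{equation}\label{eq:whole}
S_k\left(\frac{c\,\e}{\Theta}\right)\le N_k(\e)\le S_k(\e),\qquad\text{where }\ \Theta=\min\left\{\log(e+k\e),\sqrt{\log k}\right\}.
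\end{equation}
Moreover, if $\e\le1/k$ then both $N_k(\e)^{2/(k-1)}$ and $S_k(\e)^{2/(k-1)}$ are of the form
\begin{equation}\label{eq:sharp}
\frac{k\e}{\pi e}\,\exp\left(O\Big(k\e+\Big(\frac{\log k}{k}\Big)^{1/3}\Big)\right),
\end{equation}
with a universal implied constant.
\end{theorem}

In particular $N_k(\e)\ge S_k((1-o(1))\e)$ as $k\to\infty$ and $k\e\to0$. Theorem~\ref{thm:main} falls short of the exact conjecture. It is not precise enough at $\rho=-1/(k-1)$ to determine the approximation ratio of Max-$k$-Cut.

The exponent $(k-1)/2$ has a topological meaning, which extends to all $H$. Let $d(H)$ be the largest $d$ for which there exist $\alpha>0$ and a map $\kappa:S^{d-1}\to[k]$ such that
\begin{equation}\label{eq:borsuk}
\|x+y\|_2\le\alpha\ \Longrightarrow\ \kappa(x)\kappa(y)\text{ is an edge of }H.
\end{equation}
Equivalently, $d(H)-1$ is the $\Z_2$-coindex of the complex $\mathrm{Hom}(K_2,H)$; see~\cite{ST}. The Borsuk--Ulam theorem gives $1\le d(H)\le k-1$, and $d(K_k)=k-1$. By contrast, $d(H)=2$ for every non-bipartite $H$ without $4$-cycles, however large its chromatic number~\cite{MZ}.

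\begin{theorem}\label{thm:coindex}
For every $H$ there are $c_H,C_H>0$ such that for all $\e\in(0,1]$,
$$c_H\,\e^{d(H)/2}\le N_H(\e)\le C_H\,\e^{d(H)/2}.$$
\end{theorem}

\medskip
\noindent{\bf Algorithms and hardness of approximation.} Let $G$ be a graph with edge weights summing to $1$. A map from its vertices to those of $H$ \emph{violates} the edges that it does not send to edges. Let $\viol_H(G)$ be the least possible violated weight. A homomorphism to a long odd cycle $C_\ell$ is a strong form of near-bipartiteness, and we ask how well it can be exploited in polynomial time.

\begin{theorem}\label{thm:complexity}
Fix $H$, an odd $\ell\ge3$ and $\eta>0$, and put $\e_\ell=1-\cos(\pi/\ell)$.
\begin{enumerate}
\item[(a)] There are $\delta>0$ and a randomized polynomial time algorithm which, given $G$ with $\viol_{C_\ell}(G)\le\delta$, finds a map to $H$ of expected violated weight at most $N_H(\e_\ell)+\eta$.
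\item[(b)] It is NP-hard to distinguish $\viol_{C_\ell}(G)\le\eta$ from $\viol_H(G)\ge N_H(\e_\ell)-\eta$.
\end{enumerate}
\end{theorem}

Since $\e_\ell\sim\pi^2/(2\ell^2)$, the two geometric theorems evaluate this threshold.

\begin{corollary}\label{cor}
For fixed $H$, the threshold in Theorem~\ref{thm:complexity} has order $\ell^{-d(H)}$. For $H=K_k$ with $k\to\infty$ and $k=o(\ell^2)$, it equals
$$\left((1+o(1))\frac{\pi k}{2e\ell^2}\right)^{(k-1)/2},$$
and Frieze--Jerrum rounding achieves a value of the same form.
\end{corollary}

We close the introduction by placing these results among earlier work. Theorem~\ref{thm:complexity} follows the known passage from Gaussian inequalities to hardness~\cite{KKMO,DMR,KN,IM}, which Raghavendra~\cite{Rag} made generic and which was applied to promise colorings in~\cite{NZ}. That passage does not evaluate the threshold, and the evaluation is our contribution. Topology has been used before to prove NP-hardness of promise homomorphism problems~\cite{KOWZ}; Corollary~\ref{cor} shows that it also determines the rate achievable in polynomial time.

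The proof of Theorem~\ref{thm:main} rests on a small ball inequality for odd Lipschitz functions (Lemma~\ref{lem:box}). It combines two classical ideas: applying the Borsuk--Ulam theorem on random great spheres, and bounding a Jacobian by Hadamard's inequality, as in Besicovitch's inequality for cubes~\cite{Bes}. The closest earlier tool is Gromov's waist theorem~\cite{Gro}, which can be used to obtain the order $\e^{(k-1)/2}$ for fixed $k$. It controls a Euclidean ball where we need a cube, so using it in our argument would lose a factor of order $k$ in $\e$. The constant $\pi e$ requires one more step, in which we smooth at a scale much larger than the noise and apply reverse hypercontractivity locally.

\section{Rounding algorithms for nearly bipartite graphs}\label{sec:alg}

\begin{proof}[Proof of Theorem~\ref{thm:complexity}(a)]
Put $r=\cos(\pi/\ell)$, and fix $f:\R^n\to\Delta_k$ with $V_{\e_\ell}(f)<N_H(\e_\ell)+\eta/2$. By approximation in $L_1(\gamma_n)$ we may take $f$ to be a finite step function with rational data. The algorithm has two steps.
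\begin{enumerate}
\item By semidefinite programming, find unit vectors $u_a$, one for each vertex of $G$, that minimize the weighted average of $|\langle u_a,u_b\rangle+r|$ over the edges $ab$, up to an additive $\delta$.
\item Draw independent standard Gaussian vectors $g_1,\ldots,g_n$. Color each vertex $a$ independently according to the distribution $f(\langle g_1,u_a\rangle,\ldots,\langle g_n,u_a\rangle)$.
\end{enumerate}
The map $j\mapsto e^{\pi i(\ell-1)j/\ell}$ sends adjacent vertices of $C_\ell$ to planar unit vectors with inner product $-r$. Hence the average found in Step 1 is at most $3\delta$. All edges but a weight of $3\sqrt\delta$ therefore satisfy $|\langle u_a,u_b\rangle+r|\le\sqrt\delta$. The probability that Step 2 violates $ab$ is a fixed continuous function of $\langle u_a,u_b\rangle$, whose value at $-r$ is $V_{\e_\ell}(f)$. It remains to take $\delta$ small.
\end{proof}

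We next estimate two explicit choices of $f$. Let $\Phi$ be the standard normal distribution function. We use the representation
\begin{equation}\label{eq:ab}
X=aZ+bG,\qquad Y=-aZ+bG,\qquad a^2=1-\frac\e2,\quad b^2=\frac\e2,
\end{equation}
where in the rest of this section $Z,G$ are independent standard Gaussian vectors.

\begin{lemma}\label{lem:simplex}
Let $m=k-1$ and $\e\in(0,1]$. Then
\begin{equation}\label{eq:S1}
S_k(\e)^{2/m}\le\frac{k\e}{\pi e}\exp\left(O\big(\e+k^{-1/2}\big)\right),
\end{equation}
and for every $t>0$,
\begin{equation}\label{eq:S2}
S_k(\e)\le ke^{-t^2/\e}+2e^{-k\Phi(-t)}.
\end{equation}
\end{lemma}

\begin{proof}
Both vectors get color $1$ exactly when $a|Z_1-Z_j|\le b(G_1-G_j)$ for all $j\ge2$. Given $Z_1$ and $G_1$, these $m$ events are independent. The density of $Z_j$ is at most $1/\sqrt{2\pi}$, so each has conditional probability at most $\frac{2b}{a\sqrt{2\pi}}(|G_1|+1)$. Therefore
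$$S_k(\e)^{2/m}\le k^{2/m}\cdot\frac{\e}{\pi(1-\e/2)}\cdot\left((\E|G_1|^m)^{1/m}+1\right)^2.$$
Stirling's formula gives $(\E|G_1|^m)^{2/m}=\frac me\,e^{O(1/m)}$, and~\eqref{eq:S1} follows.

Suppose that both vectors get color $i$ and that $bG_i\le t$. Then $\min\{X_i,Y_i\}\le t$, so all coordinates of $X$ or all coordinates of $Y$ are at most $t$. Thus $S_k(\e)\le k\Pr[bG_1>t]+2\Phi(t)^k$, which implies~\eqref{eq:S2}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:coindex}]
Let $d=d(H)$ and take $\kappa,\alpha$ as in~\eqref{eq:borsuk}. Composing $\kappa$ with a nearest point map to a finite $\alpha/3$-net, and replacing $\alpha$ by $\alpha/3$, we may assume that $\kappa$ is measurable. Color $x\in\R^d$ by $\kappa(x/\|x\|_2)$. A violation forces
$$\alpha<\left\|\frac{X}{\|X\|_2}+\frac{Y}{\|Y\|_2}\right\|_2\le\frac{2\|X+Y\|_2}{\|X\|_2},$$
and hence $a\|Z\|_2\le(1+4/\alpha)b\|G\|_2$. Since $Z$ has a bounded density on $\R^d$, this event has probability $O_H((b/a)^d)=O_H(\e^{d/2})$.
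\end{proof}

\section{Hardness}\label{sec:hard}

\subsection{Geometric estimates: odd functions and Gaussian partitions}

For $\delta>0$ define
$$t(\delta)=\int_0^\infty\frac{ds}{\sqrt{(1+\delta)e^{s^2}-1}}.$$
The expression under the root is at least $\delta e^{s^2}$. It is also at least $\delta+s^2$, and for $s\ge1$ it is at least $e^{s^2}/2$. Consequently
\begin{equation}\label{eq:t}
t(\delta)\le\sqrt{\frac{\pi}{2\delta}}\quad\text{for all }\delta>0,\qquad t(\delta)\le1+\log\frac{3}{\sqrt\delta}\quad\text{for }\delta\le1.
\end{equation}

\begin{lemma}\label{lem:box}
Let $\varphi_1,\ldots,\varphi_m:\R^n\to\R$ be smooth odd functions with $\|\nabla\varphi_i\|_2\le1$. Then for every $\delta>0$,
$$\gamma_n\left(\left\{x:\ |\varphi_i(x)|<t(\delta)\text{ for all }i\in[m]\right\}\right)\ge(1+\delta)^{-m/2}.$$
\end{lemma}

For $\varphi_i(x)=x_i$ the ratio of the two sides tends to $1$ as $\delta\to\infty$.

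\begin{proof}
Write $t=t(\delta)$, and let $U$ be the open set in question. The function
$$h(u)=\int_0^u\big((1+\delta)e^{s^2}-1\big)^{-1/2}ds$$
is an odd diffeomorphism from $\R$ onto $(-t,t)$. Define $\psi:U\to\R^m$ by $\psi_i=h^{-1}\circ\varphi_i$. Then $1+\|\nabla\psi_i\|_2^2\le(1+\delta)e^{\psi_i^2}$, so Hadamard's inequality gives
\begin{equation}\label{eq:hadamard}
e^{-\|\psi\|_2^2/2}\sqrt{\det(I_m+D\psi\,D\psi^T)}\le(1+\delta)^{m/2}\qquad\text{on }U.
\end{equation}
It therefore suffices to prove that
\begin{equation}\label{eq:crofton}
J:=\int_Ue^{-\|\psi\|_2^2/2}\sqrt{\det(I_m+D\psi\,D\psi^T)}\,d\gamma_n\ge1.
\end{equation}

Let $A$ and $B$ be independent matrices of sizes $n\times(m+1)$ and $m\times(m+1)$, with i.i.d. standard Gaussian entries. The map $v\mapsto\big(\varphi_i(Av)-h((Bv)_i)\big)_{i=1}^m$ from $S^m$ to $\R^m$ is continuous and odd. By the Borsuk--Ulam theorem it has at least two zeros. Each of them lies in the open set $\Omega_A=\{v\in S^m:Av\in U\}$ and is a zero of
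$$F(v)=Bv-\psi(Av).$$
For fixed $A$, the field $F$ on $\Omega_A$ is smooth and Gaussian, and $F(v)$ has covariance $I_m$. The map $(v,B)\mapsto F(v)$ is a submersion, so by Sard's theorem $0$ is almost surely a regular value of $F$. The Kac--Rice formula~\cite[Chapter 6]{AW} expresses the expected number of zeros as the integral of $\E[\,|\det DF(v)|\mid F(v)=0]$ times the density of $F(v)$ at $0$. Here
$$DF(v)=B|_{v^\perp}-D\psi(Av)\,A|_{v^\perp}$$
is independent of $Bv$, so the conditioning has no effect. Averaging also over $A$, we obtain
\begin{equation}\label{eq:kr}
2\le(2\pi)^{-m/2}\int_{S^m}\E\left[\mathbf 1_U(Av)\,e^{-\|\psi(Av)\|_2^2/2}\,|\det DF(v)|\right]dv.
\end{equation}
For fixed $v$, the vector $Av$ has law $\gamma_n$ and is independent of $A|_{v^\perp}$. Given $Av=x$, the columns of $DF(v)$ in an orthonormal basis of $v^\perp$ are independent centered Gaussian vectors with covariance $I_m+D\psi(x)D\psi(x)^T$. Hence the right side of~\eqref{eq:kr} equals $\beta_mJ$, where $\beta_m$ depends only on $m$. The same computation with $U=\R^n$ and $\psi=0$ shows that $\beta_m$ is the expected number of zeros of $v\mapsto Bv$ on $S^m$, which is $2$. This proves~\eqref{eq:crofton}.
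\end{proof}

We need two standard facts in order to apply Lemma~\ref{lem:box} to colorings.

\begin{lemma}\label{lem:lip}
Let $g:\R^n\to(0,1)$ be measurable and bounded away from $0$ and $1$. Let $\sigma\in(0,1]$, and put $M(z)=\E\,g(\sqrt{1-\sigma^2}\,z+\sigma W)$, where $W$ has law $\gamma_n$. Then $w=\sqrt{2\log(1/M)}$ is smooth and $\|\nabla w\|_2\le1/\sigma$.
\end{lemma}

\begin{proof}
Smoothness follows from that of the Gaussian kernel. Fix $z$ and a unit vector $u$, and let $s=\E[\langle W,u\rangle g]/M$, where $g$ is evaluated as in the definition of $M$. Jensen's inequality gives $e^{s^2}\le\E[e^{s\langle W,u\rangle}g]/M\le e^{s^2/2}/M$, so $|s|\le w$. Since $\partial_uM=\sigma^{-1}\sqrt{1-\sigma^2}\,sM$, we get $|\partial_uw|=|\partial_uM|/(Mw)\le1/\sigma$.
\end{proof}

\begin{lemma}[\cite{Bor82,MORSS}]\label{lem:reverse}
Let $W,W'$ be standard Gaussian vectors with correlation $-\varrho$, where $0\le\varrho<1$. Let $g,g'$ take values in $[0,1]$ and have means at least $e^{-\alpha^2/2}$ and $e^{-\beta^2/2}$ respectively, where $\alpha,\beta>0$. Then
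$$\E[g(W)g'(W')]\ge\exp\left(-\frac{(\alpha+\beta)^2}{2(1-\varrho^2)}\right).$$
\end{lemma}

\begin{proof}
The case $\varrho=0$ is clear. Otherwise, reflect $g'$ to make the correlation positive. Borell's reverse hypercontractive inequality states that $\E[g(W)g'(W')]\ge\|g\|_p\|g'\|_q$ whenever $p,q\in(0,1)$ and $(1-p)(1-q)\ge\varrho^2$. We have $\|g\|_p\ge(\E g)^{1/p}$, and similarly for $g'$. The choice
$$\frac1p=\frac{1+\varrho\beta/\alpha}{1-\varrho^2},\qquad\frac1q=\frac{1+\varrho\alpha/\beta}{1-\varrho^2}$$
satisfies $(1-p)(1-q)=\varrho^2$. It yields the claim with the smaller quantity $\alpha^2+2\varrho\alpha\beta+\beta^2$ in place of $(\alpha+\beta)^2$.
\end{proof}

We now fix notation for both lower bounds. Let $f:\R^n\to\Delta_k$. Mixing $f$ with a small multiple of the uniform distribution and passing to the limit, we may assume that each $f_i$ is bounded away from $0$ and $1$. For $1\le L\le1/\e$ put $\sigma=\sqrt{L\e}$ and write
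\begin{equation}\label{eq:split}
X=\sqrt{1-\sigma^2}\,Z+\sigma W,\qquad Y=-\sqrt{1-\sigma^2}\,Z+\sigma W'.
\end{equation}
Here $Z,W,W'$ are standard Gaussian vectors, $Z$ is independent of $(W,W')$, and $W,W'$ have correlation $-(1-1/L)$. The correlation of $X$ and $Y$ is then $-1+\sigma^2/L=-1+\e$, as required. Let $M_i$ and $w_i$ be the functions that Lemma~\ref{lem:lip} associates with $f_i$. Put $q=\sqrt{2\log k}$. Since $\sum_iM_i=1$,
\begin{equation}\label{eq:winner}
\min_{i\in[k]}w_i(z)\le q\qquad\text{for every }z\in\R^n.
\end{equation}

\begin{proposition}\label{prop:key}
Let $m=k-1$, $\e\in(0,1]$, $\delta>0$ and $1\le L\le1/\e$. Then
$$N_k(\e)\ge(1+\delta)^{-m/2}\exp\left(-\frac{2L}{2L-1}\left(\frac{t(\delta)}{\sqrt\e}+\sqrt{2L\log k}\right)^2\right).$$
\end{proposition}

\begin{proof}
For $i\in[m]$ let $\varphi_i(z)=\frac\sigma2\big(w_i(z)-w_i(-z)\big)$. These functions satisfy the hypotheses of Lemma~\ref{lem:box}. So the set $U$ on which they are all smaller than $t=t(\delta)$ in absolute value has measure at least $(1+\delta)^{-m/2}$.

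We claim that for each $z\in U$ there is a color $i\in[k]$ with
\begin{equation}\label{eq:color}
w_i(z)+w_i(-z)\le2q+\frac{2t}\sigma.
\end{equation}
If some $i\le m$ has $\min\{w_i(z),w_i(-z)\}\le q$, then this $i$ works, because $|w_i(z)-w_i(-z)|<2t/\sigma$. Otherwise~\eqref{eq:winner}, applied at $z$ and at $-z$, shows that $i=k$ works.

Condition on $Z=z\in U$ in~\eqref{eq:split} and take $i$ as in~\eqref{eq:color}. Then $f_i(X)$ and $f_i(Y)$ are functions of $W$ and $W'$ with means $e^{-w_i(z)^2/2}$ and $e^{-w_i(-z)^2/2}$. Apply Lemma~\ref{lem:reverse} with $\varrho=1-1/L$, so that $1-\varrho^2=(2L-1)/L^2$. This gives
$$\E[f_i(X)f_i(Y)\mid Z=z]\ge\exp\left(-\frac{2L^2}{2L-1}\Big(q+\frac t\sigma\Big)^2\right)=\exp\left(-\frac{2L}{2L-1}\Big(q\sqrt L+\frac t{\sqrt\e}\Big)^2\right).$$
Thus the conditional expectation of $\sum_jf_j(X)f_j(Y)$ obeys this bound throughout $U$. Integrating over $U$ completes the proof.
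\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality $N_k\le S_k$ holds by definition. Take $\delta=\pi/(m\e)$ in Proposition~\ref{prop:key}. By~\eqref{eq:t} we have $t(\delta)^2\le m\e/2$, so for all $1\le L\le1/\e$,
\begin{equation}\label{eq:explicit}
N_k(\e)^{2/m}\ge\frac{m\e}{\pi+m\e}\exp\left(-\frac{2L}{2L-1}\Big(1+2\sqrt{\frac{L\log k}{m}}\Big)^2\right).
\end{equation}
Suppose that $\e\le1/k$. Let $\theta=((\log k)/m)^{1/3}\le1$ and $L=1/\theta\le k$. The exponential in~\eqref{eq:explicit} is then at least $\exp(-(1+\theta)(1+2\theta)^2)=e^{-1-O(\theta)}$. Together with~\eqref{eq:S1} this proves~\eqref{eq:sharp}.

We turn to the left inequality in~\eqref{eq:whole}. Note that $\Theta\ge\sqrt{\log2}>0.8$. Let $K\ge1$ be a universal constant, to be chosen below.

If $k\e\le K$, then~\eqref{eq:explicit} with $L=1$ gives $N_k(\e)^{2/m}\ge c_1k\e$, where $c_1>0$ depends only on $K$. By~\eqref{eq:S1} we have $S_k(\e')^{2/m}\le C_1k\e'$ for all $\e'\in(0,1]$, with $C_1$ universal. So~\eqref{eq:whole} holds in this case once $c$ is small enough.

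Now let $k\e>K$, and put $\Lambda=\log(e+k\e)\ge1$. Then $\log k\le\Lambda+1/\e\le2\Lambda/\e$. Apply Proposition~\ref{prop:key} with $L=1$ and $\delta=1/(k\e)$. By~\eqref{eq:t} we have $t(\delta)\le3\Lambda$, and hence
$$N_k(\e)\ge\exp\left(-\frac1{2\e}-\frac{2(3\Lambda+2\Lambda)^2}{\e}\right)\ge e^{-51\Lambda^2/\e}.$$
Lemma~\ref{lem:reverse} with $\varrho=1-\e$, applied to a color of mean at least $1/k$, also gives $N_k(\e)\ge e^{-4(\log k)/\e}$. Use the first bound if $\Theta=\Lambda$. Otherwise use the second, noting that then $\log k\le\Lambda\Theta$. In both cases
\begin{equation}\label{eq:51}
N_k(\e)\ge e^{-51\Lambda\Theta/\e}.
\end{equation}
On the other hand, \eqref{eq:S2} with $t=\sqrt\Lambda$ gives
$$S_k(c\e/\Theta)\le ke^{-\Lambda\Theta/(c\e)}+2e^{-k\Phi(-\sqrt\Lambda)}.$$
Since $k\le e^{4\Lambda\Theta/\e}$, the first term is at most $e^{-52\Lambda\Theta/\e}$ when $c\le1/56$. As $k\e\to\infty$, the quantity $k\e\,\Phi(-\sqrt\Lambda)$ has order $\sqrt{k\e/\Lambda}$. We may thus fix $K$ so that it exceeds $53\Lambda^2$ whenever $k\e>K$, and then the second term is at most $2e^{-53\Lambda^2/\e}$. Each term is at most half the right side of~\eqref{eq:51}, which finishes the proof.
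\end{proof}

\begin{remark}
For linear $\varphi_i$, \v Sid\'ak's inequality~\cite{Sid} bounds the measure of $\{\max_i|\varphi_i|<t\}$ from below by $(2\Phi(t)-1)^m$. If this bound held for all odd $1$-Lipschitz functions, the argument above would give~\eqref{eq:whole} with $\Theta=1$. We were not able to prove it.
\end{remark}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:coindex}]
Let $d=d(H)$ and use~\eqref{eq:split} with $L=1$. Then $\sigma=\sqrt\e$, and $X,Y$ are independent given $Z$. Let $O$ be the set of $z$ for which some $(i,j)\in\overline E$ satisfies $w_i(z),w_j(-z)\le q+1$. We have
\begin{equation}\label{eq:O}
V_\e(f)=\sum_{(i,j)\in\overline E}\E[M_i(Z)M_j(-Z)]\ge e^{-(q+1)^2}\gamma_n(O).
\end{equation}
Fix a smooth $\zeta:\R\to[0,1]$ with $|\zeta'|\le2$ that equals $1$ on $(-\infty,q]$ and $0$ on $[q+1,\infty)$. Put
$$\chi(z)=\sum_{(i,j)\in\overline E}\zeta(w_i(z))\,\zeta(w_j(-z)).$$
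By Lemma~\ref{lem:lip}, $0\le\chi\le k^2\mathbf 1_O$ and $\|\nabla\chi\|_2\le4k^2\e^{-1/2}\mathbf 1_O$.

Let $A$ be any $n\times(d+1)$ matrix, and set $u(v)=\chi(Av)$ for $v\in S^d$. We claim that $\max u\ge1$. By~\eqref{eq:winner} we can choose $\kappa:S^d\to[k]$ with $w_{\kappa(v)}(Av)\le q$ for all $v$. By the maximality of $d$, this map fails~\eqref{eq:borsuk} for every $\alpha>0$. So there are sequences $v_s,v_s'\in S^d$ with $v_s+v_s'\to0$ and $(\kappa(v_s),\kappa(v_s'))\in\overline E$. Along a subsequence this pair of colors is a constant $(i,j)$ and $v_s$ converges to some $v$. Then $w_i(Av),w_j(-Av)\le q$, which proves the claim.

Let $p=d+1$. Morrey's inequality, on a geodesic ball of radius $\sqrt\e$ centered at a maximum point of $u$, gives
$$1\le C_d\,\e^{-d/2}\int_{S^d}\left(u^p+\e^{p/2}\|\nabla_{S^d}u\|_2^p\right)dv.$$
Now let $A$ have i.i.d. standard Gaussian entries and take expectations. For fixed $v$, the vector $Av$ has law $\gamma_n$. Given $Av$, the gradient $\nabla_{S^d}u(v)$ is $\|\nabla\chi(Av)\|_2$ times a standard Gaussian vector in $v^\perp$. Hence $1\le C_{d,k}\,\e^{-d/2}\gamma_n(O)$, with a constant independent of $n$. Substituting into~\eqref{eq:O} completes the proof.
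\end{proof}

\subsection{A dictatorship test on powers of an odd cycle}

Identify the vertices of $C_\ell$ with $\Z_\ell$. Let $x$ be uniform in $\Z_\ell^R$, and obtain $y$ by adding an independent uniform sign to each coordinate of $x$. For $F:\Z_\ell^R\to\Delta_k$ define
$$Q(F)=\sum_{(i,j)\in\overline E}\E[F_i(x)F_j(y)].$$
Choose a real orthonormal eigenbasis, containing the constant function, for the simple random walk on $\Z_\ell$. The eigenvalues of the nonconstant basis functions are $\cos(2\pi j/\ell)$ for $1\le j<\ell$. They lie in $[-r,r]$, where $r=\cos(\pi/\ell)$. Each $F_i$ is a multilinear polynomial in these functions of the $R$ coordinates. As usual, $\infl_a^{\le D}(F_i)$ is the sum of the squared coefficients of the monomials of degree at most $D$ that involve coordinate $a$.

\begin{lemma}\label{lem:test}
For every $\eta>0$ there are $\tau>0$ and $D\in\mathbb N$, independent of $R$, with the following property. If $\infl_a^{\le D}(F_i)\le\tau$ for all $a$ and $i$, then $Q(F)\ge N_H(\e_\ell)-\eta$.
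\end{lemma}

\begin{proof}
Obtain $P_i$ from $F_i$ by multiplying its part of degree $j$ by $(1-\beta)^j$. This changes $Q$ by at most $k^2\sup_jr^j(1-(1-\beta)^{2j})$. Fix $\beta>0$ so that the change is at most $\eta/2$.

Replace the values of each nonconstant basis function at $x_a$ and at $y_a$ by a pair of standard Gaussians whose correlation is the corresponding eigenvalue. Do this independently for different basis functions and coordinates, and call the resulting vectors $\widetilde X,\widetilde Y$. Multilinearity gives
$$\E[P_i(\widetilde X)P_j(\widetilde Y)]=\E[P_i(x)P_j(y)].$$
By the invariance principle~\cite[Theorem 3.20]{MOO}, the $L_2$ norm of the distance from $P_i(\widetilde X)$ to $[0,1]$ tends to $0$, uniformly in $F$ and $R$, as $\tau\to0$ with $D=\lceil\log(1/\tau)\rceil$.

Since $\sum_iP_i=1$, the functions $f_i=(P_i)_+/\sum_j(P_j)_+$ define a map to $\Delta_k$, and $\sum_i|f_i-P_i|\le2\sum_i(P_i)_-$. So for small $\tau$,
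$$Q(F)\ge\sum_{(i,j)\in\overline E}\E[f_i(\widetilde X)f_j(\widetilde Y)]-\eta.$$
Finally, a standard Gaussian pair with correlation $\lambda\in[-r,r]$ can be written as
$$\left(\sqrt{1-s}\,X'+\sqrt s\,T,\ \sqrt{1-s}\,Y'+\sqrt s\,T\right),\qquad s=\frac{\lambda+r}{1+r},$$
where $X',Y'$ have correlation $-r=-1+\e_\ell$ and $T$ is an independent standard Gaussian. Do this in every coordinate and condition on all the variables $T$. The sum above becomes an average of values of $V_{\e_\ell}$, each of which is at least $N_H(\e_\ell)$.
\end{proof}

\subsection{The reduction from unique games to graph coloring}

A unique game consists of a bipartite graph on $\mathcal V\cup\mathcal W$, a probability distribution on its edges, and a permutation $\pi_{vw}$ of $[R]$ for each edge. A labeling $\lambda$ satisfies the edge $vw$ if $\pi_{vw}(\lambda(w))=\lambda(v)$. We use the Unique Games Theorem~\cite{OAIugc} in its bipartite form: for every $\xi>0$ there is $R$ for which it is NP-hard to distinguish games of value at least $1-\xi$ from games of value at most $\xi$.

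\begin{proof}[Proof of Theorem~\ref{thm:complexity}(b)]
Given a game, define a weighted graph $G$ on $\mathcal W\times\Z_\ell^R$ as follows. Sample $v\in\mathcal V$ from the marginal of the edge distribution, and two conditionally independent neighbors $w,w'$ of $v$. Sample $x,y$ as in the previous subsection. Output the edge joining $(w,x\circ\pi_{vw})$ to $(w',y\circ\pi_{vw'})$, where $(x\circ\pi)_a=x_{\pi(a)}$.

\medskip\noindent{\bf Completeness.} Suppose that $\lambda$ has value at least $1-\xi$, and send $(w,x)$ to $x_{\lambda(w)}\in\Z_\ell$. If $vw$ and $vw'$ are both satisfied, the sampled edge is sent to $x_{\lambda(v)}y_{\lambda(v)}$, which is an edge of $C_\ell$. Hence $\viol_{C_\ell}(G)\le2\xi$.

\medskip\noindent{\bf Soundness.} Regard a map from $G$ to $H$ as a family of functions $F_w:\Z_\ell^R\to\Delta_k$. Put $F_v(x)=\E_w[F_w(x\circ\pi_{vw})]$, where $w$ is a random neighbor of $v$. The violated weight equals $\E_v[Q(F_v)]$. Suppose that it is less than $N_H(\e_\ell)-\eta$, and take $\tau,D$ from Lemma~\ref{lem:test} applied with $\eta/2$.

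For at least an $\eta/2$ fraction of the vertices $v$ there are then $a$ and $i$ with $\infl_a^{\le D}(F_{v,i})>\tau$. Give such a vertex the label $a$. By convexity of the influences, at least a $\tau/2$ fraction of its neighbors $w$ satisfy
$$\infl^{\le D}_{\pi_{vw}^{-1}(a)}(F_{w,i})\ge\tau/2.$$
Each $w$ has at most $2kD/\tau$ coordinates with such an influence on some $F_{w,i}$. Label $w$ by one of them at random, and label all remaining vertices arbitrarily. The expected value of this labeling is at least $\eta\tau^2/(8kD)$.

Choose $\xi$ smaller than this number and smaller than $\eta/2$. Games of value at least $1-\xi$ then give $\viol_{C_\ell}(G)\le\eta$, and games of value at most $\xi$ give $\viol_H(G)\ge N_H(\e_\ell)-\eta$.
\end{proof}

\end{document}
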